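\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{plain}
\newtheorem*{TheoremA}{Theorem \ref{visits}}
\newtheorem*{TheoremB}{Theorem \ref{measures}}
\newtheorem*{TheoremC}{Theorem \ref{digits}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1 \rVert}

\begin{document}

\title{Orbits of $\times p$ and $\times q$ cannot be sparse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p,q\geq 2$ be coprime. We show that if $x$ is irrational and not a Liouville number, then every interval of the circle contains $N^{2-o(1)}$ of the points $p^aq^bx$ with $a,b\leq N$. We prove Furstenberg's $\times p,\times q$ conjecture for a class of zero entropy measures, namely those which are almost periodic in the mean at a polynomial rate. We also show that for almost all $n$, the base $p$ expansion of $q^n$ has $n^{1-o(1)}$ nonzero digits; the earlier bounds known to us are logarithmic in $n$. The three results come from a single estimate, uniform in $x$, on the set of $(a,b)$ for which $p^aq^bx$ is far from an integer.
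\end{abstract}

\maketitle

\section*{Introduction}

Base $p$ expansions turn multiplication by $p$ on the circle $\T=\R/\Z$ into the shift on $p$ symbols, so every subshift of low word complexity supplies $\times p$-invariant measures with a great deal of order. Creutz and Pavlov \cite{CP23} showed that an infinite transitive subshift with eventually at most $Cn$ words of length $n$, where $C<4/3$, has discrete spectrum, and they later reached the optimal constant $3/2$ for minimal subshifts \cite{CP24}. The proof in \cite{CP23} goes through \textbf{mean almost periodicity}: there are integers $d_k$ such that a sequence of the subshift and its shift by $d_k$ disagree on a set whose density is exponentially small in $k$.

Order of this kind should not survive a second multiplication. Fix coprime integers $p,q\geq2$, and call a Borel probability measure on $\T$ \textbf{invariant} if both $\times p$ and $\times q$ preserve it. \textbf{Furstenberg's conjecture} asserts that Lebesgue measure is the only nonatomic invariant measure. The following results are known about the conjecture and about the related problem of writing powers of $q$ in base $p$.

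\begin{enumerate}
\item If $x$ is irrational, then $\{p^aq^bx : a,b\geq0\}$ is dense in $\T$ (\cite{Fur67}). For non-Liouville $x$ there is an effective rate of density (\cite{BLMV}).
\item Lebesgue measure is the only ergodic invariant measure of positive entropy (\cite{Rud90}, \cite{Joh92}).
\item The number of nonzero base $p$ digits of $q^n$ tends to infinity (\cite{SS73}), as does the number of digit changes (\cite{BFN}). The number of nonzero digits is at least of order $\log n/\log\log n$ (\cite{Ste80}).
\item Equidistribution in $n$ controls the first and last $O(\log n)$ digits of $q^n$ for most $n$ (see \cite{Lag09} and \cite{DW16}, both motivated by a problem of Erd\H{o}s \cite{Erd79}).
\end{enumerate}

For recent results on individual powers of $3$, see \cite{Bug26} and \cite{Step26}.

By (2), what remains of the conjecture is the case of zero entropy, and measures of low complexity are the extreme instance of it. Result (1) rules out a measure carried by a low complexity subshift, since the support is too small. It does not apply to the image of such a measure under a measurable factor map, because the image can have full support. To treat these images one must know how \emph{often} an orbit visits an interval. We determine the exponent of the number of visits, and draw consequences for measures and for digits. Below, $\nm{y}$ is the distance from $y$ to the nearest integer.

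\begin{TheoremA}
Let $x$ be irrational, let $I\subset\T$ be a nonempty open interval, and let $\eps>0$. Then
\[
\#\{0\leq a,b\leq N : p^aq^bx\in I\}\geq N^{2-\eps}
\]
for infinitely many $N$. If $x$ is not a Liouville number, this holds for all sufficiently large $N$.
\end{TheoremA}

\begin{TheoremB}
Let $\mu$ be an invariant measure. If for some $\delta>0$
\[
\min_{1\leq d\leq N}\int\nm{p^dx-x}\,d\mu(x)=O(N^{-\delta}),
\]
then $\mu(\Q/\Z)=1$.
\end{TheoremB}

\begin{TheoremC}
For every $\eps>0$ there is $\delta>0$ such that, for all large $N$, the base $p$ expansion of $q^n$ has at least $N^{1-\eps}$ digit changes for all but at most $N^{1-\delta}$ of the integers $1\leq n\leq N$. Moreover, each word on $\{0,\ldots,p-1\}$ occurs at least $N^{2-\eps}$ times in total in the expansions of $q,q^2,\ldots,q^N$, once $N$ is large enough.
\end{TheoremC}

In particular, for $n$ in a set of density one, $3^n$ has $n^{1-o(1)}$ ones in binary and $2^n$ has $n^{1-o(1)}$ nonzero digits in ternary. We know of no earlier lower bound by a power of $n$, even along a subsequence. The exponents $1$ and $2$ in Theorems~\ref{visits} and~\ref{digits} are best possible.

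The hypothesis of Theorem~\ref{measures} forces zero entropy. It is satisfied by the Sturmian subshifts and by the subshifts of \cite{CP23} with bounded parameters. It is also satisfied by their images under any measurable factor map which can be approximated by block maps at a polynomial rate, and by images of toral rotations under maps of positive $L^1$ smoothness (Corollary~\ref{factors}). So none of these is a counterexample to Furstenberg's conjecture.

We do not prove the conjecture, and we cannot remove the rate from Theorem~\ref{measures}, so discrete spectrum as such is not excluded. Theorem~\ref{digits} gives no information about a prescribed $n$. All of our thresholds are ineffective.

The proofs concern the set of $(a,b)$ at which $p^aq^bx$ is close to an integer. This set is a disjoint union of triangles, in a picture familiar from linear cellular automata and from Ledrappier's example \cite{Led78}. Triangles can fill almost all of a region, as they do in the Sierpi\'nski gasket. The residual set of a packing by similarly oriented triangles was studied by Eggleston \cite{Egg53}. We show that the triangles arising from $\times p$ and $\times q$ obey an extra constraint: if their top sides lie on well separated rows, then the sum of their widths is at most a constant times the size of the ambient square. This is deduced from the Subspace Theorem, used in a large dimension so that many small gains outweigh one loss, an idea due to Bugeaud, Corvaja and Zannier \cite{BCZ}.

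Cutting the packing by a typical row, as in Wesler's argument for packings of discs \cite{Wes60}, we find that a fixed proportion of the row escapes all large triangles. The Subspace Theorem gives this over only boundedly many scales at a time. However, the proportion depends neither on $x$ nor on the number of scales, so the estimate can be iterated with a negligible loss in the exponent. This last step is in the spirit of the local entropy averages of Hochman and Shmerkin \cite{HS12}.

\section{Definitions and preliminaries}

The coprime integers $p,q\geq2$ are fixed, and all constants may depend on them. We put
\[
\kappa=\frac{\log q}{\log p},\qquad D=\lceil\kappa\rceil,\qquad \eta=\frac1{2pq}.
\]
The choice of $\eta$ ensures that $\nm{ry}=r\nm{y}$ whenever $\nm{y}<\eta$ and $r$ is an integer with $1\leq r\leq pq$. Elements of $\Z^2$ are called \textbf{sites}, and \textbf{row} $b$ is $\Z\times\{b\}$. We identify a site in a given row with its first coordinate. A set of integers is \textbf{$h$-separated} if distinct elements differ by at least $h$.

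\begin{definition}
For $x\in\R$, the site $(a,b)$ is \textbf{marked} (for $x$) if $\nm{p^aq^bx}\geq\eta$.
\end{definition}

Replacing $x$ by $p^aq^bx$ translates the set of marked sites. For $a,b\geq0$, whether $(a,b)$ is marked depends only on $x$ modulo $1$.

\begin{lemma}\label{prop}
If $m\geq0$ is an integer and $\nm{p^aq^bx}\geq\eta p^{-m}$, then row $b$ has a marked site in $[a,a+m]$. If $(a,b)$ is marked and $t\geq0$ is an integer, then row $b-t$ has a marked site in $[a,a+Dt]$.
\end{lemma}

\begin{proof}
If no site of row $b$ in $[a,a+m]$ were marked, we would have $\nm{p^{a+m}q^bx}=p^m\nm{p^aq^bx}\geq\eta$, a contradiction. The second statement follows from the first, since $\nm{p^aq^{b-t}x}\geq q^{-t}\nm{p^aq^bx}\geq\eta p^{-Dt}$.
\end{proof}

\begin{definition}
For $x\in\R$ and $\gamma\in\Z[1/pq]$, the \textbf{triangle} of $\gamma$ is
\[
T_\gamma=\{(a,b)\in\Z^2 : p^aq^b\gamma\in\Z \text{ and } p^aq^b|x-\gamma|<\eta\}.
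\]
Its \textbf{top} is the least integer $\beta$ with $q^\beta\gamma\in\Z[1/p]$, or $-\infty$ if $\gamma=0$.
\end{definition}

Because $p$ and $q$ are coprime, the condition $p^aq^b\gamma\in\Z$ is equivalent to $a\geq\alpha$ and $b\geq\beta$, where $\beta$ is the top and $\alpha$ is defined symmetrically. We picture $b$ as increasing downwards.

\begin{lemma}\label{tri}
The triangles have the following properties.
\begin{enumerate}
\item Every unmarked site lies in exactly one triangle, and marked sites lie in none. The nonempty intersections of triangles with a row are the maximal intervals of unmarked sites in that row.
\item If $(a,b)\in T$, $t\geq0$, and $T$ has top at most $b-t$, then $(a',b-t)\in T$ for all integers $a\leq a'\leq a+\kappa t$.
\item If $t\geq 0$ is an integer and two distinct triangles meet row $b$ and have tops at most $b-t$, then more than $\kappa t$ sites of row $b$ lie between them.
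\end{enumerate}
\end{lemma}

\begin{proof}
The site $(a,b)$ lies in $T_\gamma$ exactly when it is unmarked and $p^aq^b\gamma$ is the integer nearest to $p^aq^bx$. If $(a,b)\in T_\gamma$, then $p^{a+1}q^b\gamma$ is an integer within $p\eta<1/2$ of $p^{a+1}q^bx$. So $(a+1,b)$ is either marked or in $T_\gamma$. Since a triangle meets a row in an interval, this proves (1). Part (2) holds because $p^{a'}q^{b-t}\leq p^aq^b$.

For (3), let $r$ be the last site in row $b$ of the triangle on the left, and let $l>r$ be the first site of the other. By (2), in row $b-t$ the first triangle contains $r,\ldots,r+\lfloor\kappa t\rfloor$ and the second contains $l$. By (1), $l\geq r+\lfloor\kappa t\rfloor+2$.
\end{proof}

We need two results from the literature. The first is Schlickewei's extension \cite{Sch77} of Schmidt's Subspace Theorem; see also \cite{Bilu}. We write $v_\ell$ for the $\ell$-adic valuation and $|y|_\ell=\ell^{-v_\ell(y)}$.

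\begin{lemma}[Subspace Theorem]\label{subspace}
Let $n\geq2$, and let $S$ consist of $\infty$ and finitely many primes. For each $v\in S$, let $L_{v,1},\ldots,L_{v,n}$ be linearly independent linear forms in $n$ variables with rational coefficients. For every $\eps>0$, the nonzero $y\in\Z^n$ satisfying
\[
\prod_{v\in S}\prod_{i=1}^n|L_{v,i}(y)|_v\leq\Big(\max_i|y_i|\Big)^{-\eps}
\]
lie in finitely many proper subspaces of $\Q^n$.
\end{lemma}

The second is Furstenberg's theorem \cite{Fur67} that a proper closed subset of $\T$ which is mapped into itself by $\times p$ and $\times q$ is finite. We use it in the following form.

\begin{lemma}\label{furst}
For every nonempty open interval $I\subset\T$ there are integers $k,B\geq1$ such that, whenever $\nm{ky}\geq\eta$, we have $p^aq^by\in I$ for some $0\leq a,b\leq B$.
\end{lemma}

\begin{proof}
The set of points whose orbits avoid $I$ is closed, proper, and mapped into itself by both multiplications. It is therefore finite, and so consists of rationals. Let $k$ be a common denominator for them. The compact set $\{y:\nm{ky}\geq\eta\}$ is then covered by the open sets $\{y : p^aq^by\in I\}$ with $a,b\geq0$, and finitely many of these suffice.
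\end{proof}

\section{Structure of the set of marked sites}

All of our theorems rest on the following proposition, which says that one marked site forces a great many others nearby.

\begin{proposition}\label{main}
For every $\eps>0$ there are $\delta>0$ and $M_0$ with the following property. Let $x\in\R$, let $(a_0,b_0)$ be marked for $x$, and let $M\geq M_0$ be an integer. Then all but at most $M^{1-\delta}$ of the rows $b\in(b_0-M,b_0]$ contain at least $M^{1-\eps}$ marked sites in $[a_0-2DM,\,a_0+6DM]$.
\end{proposition}

The arithmetic content of the proof lies in the next lemma.

\begin{lemma}\label{perimeter}
For every $n\geq1$ there is an integer $g(n)\geq1$ with the following property. Let $x\in\R$, let $W$ be a positive integer, and let $T_1,\ldots,T_n$ be triangles whose tops satisfy
\[
\beta_1\geq g(n),\qquad \beta_{i+1}-\beta_i\geq g(n)\quad(1\leq i<n),\qquad \beta_n\leq W.
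\]
Suppose that $T_i$ has $m_i\geq1$ sites in $[0,W)\times\{\beta_i\}$. Then $m_1+\cdots+m_n\leq4DW$.
\end{lemma}

\begin{proof}
The case $n=1$ is trivial, so let $n\geq2$, and suppose that $\sum m_i>4DW$. We will reach a contradiction if $g=g(n)$ is large enough.

Write $T_i=T_{\gamma_i}$, let $(a_i,\beta_i)$ be the first of the $m_i$ sites, and put $u_i=p^{a_i}q^{\beta_i}$. Since $(a_i+m_i-1,\beta_i)\in T_i$ and $\eta<1/p$,
\begin{equation}\label{approx}
u_i\gamma_i\in\Z,\qquad |x-\gamma_i|<\frac1{u_ip^{m_i}},\qquad u_ip^{m_i}\leq(pq)^W.
\end{equation}
By the definition of the top,
\begin{equation}\label{top}
q^{\beta_i}\gamma_i\in\Z[1/p],\qquad q^{\beta_i-1}\gamma_i\notin\Z[1/p].
\end{equation}
As $u_i\in\Z$ and $\beta_i\geq1$, both \eqref{approx} and \eqref{top} are preserved when one integer is subtracted from $x$ and from all the $\gamma_i$. We use nothing else about the triangles, so we may assume that $0\leq x<1$ and $|\gamma_i|\leq2$. Then $y=(pq)^W(\gamma_1,\ldots,\gamma_n)$ is a nonzero integer vector with $\max|y_i|\leq2(pq)^W$.

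Choose $j$ so that $u_jp^{m_j}$ is maximal, and let $S$ consist of $\infty$ and the primes dividing $pq$. At $\infty$ take the forms $Y_j$ and $Y_i-Y_j$ for $i\neq j$. At each prime of $S$ take the forms $Y_1,\ldots,Y_n$. By the product formula, the double product in Lemma~\ref{subspace} has the same value at $y$ as at $(\gamma_1,\ldots,\gamma_n)$. By \eqref{approx},
\[
|\gamma_i-\gamma_j|\leq\frac2{u_ip^{m_i}}\qquad\text{and}\qquad\prod_{\ell\mid pq}|\gamma_i|_\ell\leq u_i .
\]
The double product is therefore at most
\[
2^n\prod_{i\neq j}\frac1{u_ip^{m_i}}\prod_{i=1}^nu_i
=2^n\,u_jp^{m_j}\,p^{-\sum m_i}\leq2^n(pq)^{W}p^{-4DW}\leq2^n(pq)^{-W},
\]
where the last step uses $p^{2D}\geq pq$. Since $W\geq g$, this is at most $(\max|y_i|)^{-1/2}$ when $g$ is large in terms of $n$.

Apply Lemma~\ref{subspace} to each of the $n$ possible systems of forms. We obtain a finite set $\mathcal C$ of nonzero integer vectors, depending only on $n$, $p$ and $q$, such that $\sum c_i\gamma_i=0$ for some $c\in\mathcal C$. Let $i$ be the largest index with $c_i\neq0$. All earlier tops are at most $\beta_i-g$, so \eqref{top} gives $c_iq^{\beta_i-g}\gamma_i\in\Z[1/p]$. Also by \eqref{top}, some prime $\ell\mid q$ has $v_\ell(q^{\beta_i-1}\gamma_i)<0$. Hence $v_\ell(c_i)>(g-1)v_\ell(q)\geq g-1$, and so $|c_i|\geq2^g$. This is impossible once $2^g$ exceeds the absolute values of all entries of the vectors in $\mathcal C$.
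\end{proof}

We may and do take $g$ to be nondecreasing. The next lemma shows that well spaced intervals of boundedly many types cannot fill a line segment.

\begin{lemma}\label{cheese}
Let $J$ be an interval of length $3L$, let $0<\vartheta\leq1/4$, and let $\mathcal F$ be a finite family of subintervals of $J$, none of which contains the middle third of $J$. Suppose that each $E\in\mathcal F$ has a positive weight $w(E)$ with $|E|\leq w(E)\leq4L$, that the weights take at most $R$ values, and that
\[
\operatorname{dist}(E,E')\geq\vartheta\min(w(E),w(E'))\qquad\text{for } E\neq E'.
\]
Then the part of $J$ not covered by $\mathcal F$ has length at least $(1+2/\vartheta)^{-R}|J|$.
\end{lemma}

\begin{proof}
Let $w_1>w_2>\cdots$ be the values of the weight. Let $U_0=J$, and let $U_j$ be what is left of $U_{j-1}$ after removing the intervals of weight $w_j$.

Let $E$ have weight $w_j$. Since $E$ does not contain the middle third, $J$ extends for a length at least $L\geq\vartheta w_j/2$ on one side of $E$. Attach to $E$ the adjacent open interval of length $\vartheta w_j/2$ on that side. By the spacing hypothesis, these attached intervals are pairwise disjoint and miss every member of $\mathcal F$ of weight at least $w_j$. So they lie in $U_j$, and their total length is at least $\frac\vartheta2(|U_{j-1}|-|U_j|)$. Therefore $|U_{j-1}|\leq(1+2/\vartheta)|U_j|$, and the claim follows.
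\end{proof}

We now combine these lemmas to pass from scale $M$ to scale $M/K$. It is essential that the constant $c$ below does not depend on $K$.

\begin{lemma}\label{step}
For every $0<\eps<1$ there is $0<c\leq1$ with the following property. Let $K\geq2$ and $h\geq g(K)$ be integers, put $M=Kh$, and let $(a_0,b_0)$ be marked for some $x\in\R$. Then every row $b_0-jh$ with $0\leq j<K$ has a marked site in $[a_0-DM,\,a_0+2DM)$. For all but at most $\eps K$ values of $j$, it has an $h$-separated set of at least $cK$ marked sites in that interval.
\end{lemma}

\begin{proof}
After translating, we may assume that $(a_0,b_0)=(DM,M)$. The interval is then $J=[0,3DM)$, and the rows in question are $h,2h,\ldots,Kh$. By Lemma~\ref{prop}, each of them has a marked site in the middle third $[DM,2DM)$ of $J$. This proves the first assertion.

Put $W=4DM$. For a triangle $T$ with top $\beta$ which meets $J\times[0,M]$, let $e(T)=\max(\beta,0)$, and let $m(T)$ be the number of sites of $T$ in $[0,W)\times\{e(T)\}$. Since $\kappa M\leq DM$, Lemma~\ref{tri}(2) shows that if $T$ meets $J\times\{b\}$ and $0\leq b\leq M$, then
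\begin{equation}\label{life}
\#\big(T\cap(J\times\{b\})\big)\leq m(T)\qquad\text{and}\qquad0\leq b-e(T)<m(T)/\kappa .
\end{equation}

Say that $T$ has \textbf{type} $i$ if $ih\leq e(T)<(i+1)h$, so that $0\leq i\leq K$. Let $m_i$ be the largest value of $m(T)$ among triangles of type $i$, or $0$ if there are none. For $i\geq1$, the number $e(T)$ is the top of $T$. Choose a triangle attaining each nonzero $m_i$, and apply Lemma~\ref{perimeter} once to the odd types and once to the positive even types. Since $m_0\leq W$, we get
\begin{equation}\label{sum}
\sum_{i=0}^Km_i\leq9DW=36D^2M.
\end{equation}

Set
\[
\kappa_0=\min(\kappa,1),\qquad\theta=\frac{\eps}{216D^2},\qquad R=\left\lceil\frac{216D^2}{\kappa_0\eps}\right\rceil .
\]
Call the type $i$, and every triangle of that type, \textbf{heavy} if $\theta m_i\geq h$. For a heavy type $i$, say that
\begin{itemize}
\item row $b$ is \textbf{close} to $i$ if $ih\leq b<ih+2\theta m_i$; and
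\item row $b$ is \textbf{reached} by $i$ if $ih\leq b<(i+1)h+m_i/\kappa$.
\end{itemize}
Among the multiples of $h$, at most $3\theta m_i/h$ are close to $i$, and at most $3m_i/(\kappa_0h)$ are reached by $i$. By \eqref{sum}, at most $108D^2\theta K=\eps K/2$ of our rows are close to some heavy type. Likewise, at most $108D^2K/(\kappa_0R)\leq\eps K/2$ of them are reached by more than $R$ heavy types. Discard both sets of rows, and let $b$ be one of those remaining.

Suppose that a triangle $T$ of heavy type $i$ meets $J\times\{b\}$. By \eqref{life}, $b$ is reached by $i$, so at most $R$ types arise in this way. Since $b$ is not close to $i$,
\[
b-e(T)>2\theta m_i-h\geq\theta m_i .
\]
Represent each site $a$ by the real interval $[a,a+1)$. Let $\mathcal F$ consist of the nonempty intersections of heavy triangles with $J\times\{b\}$, and give an intersection of type $i$ the weight $m_i$. By \eqref{life}, its length is at most its weight, which is at most $4DM$. By Lemma~\ref{tri}(3), members of $\mathcal F$ of types $i$ and $i'$ are at distance more than $\kappa\theta\min(m_i,m_{i'})$. No member contains the middle third of $J$, because that contains a marked site.

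Lemma~\ref{cheese} thus applies with $L=DM$ and $\vartheta=\kappa_0\theta$. It shows that at least $3Dc_1M$ sites of $J\times\{b\}$ lie in no heavy triangle, where $c_1=(1+2/\vartheta)^{-R}$ depends only on $\eps$.

By \eqref{life}, a triangle which is not heavy has fewer than $h/\theta$ sites in $J\times\{b\}$. So by Lemma~\ref{tri}(1), each of the sites just found is within distance $h/\theta$ of a marked site of $J\times\{b\}$. Let $A$ be a maximal $h$-separated set of marked sites of $J\times\{b\}$. Each of our sites is then within distance $2h/\theta$ of $A$, and so
\[
3Dc_1M\leq(4h/\theta+1)|A|\leq5h|A|/\theta .
\]
Hence $|A|\geq cK$ with $c=c_1\theta/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
We may assume that $\eps<1$. Put $\eps_1=\eps/6$, and let $c$ be given by Lemma~\ref{step} for $\eps_1$. Choose $K\geq2$ with $K^{\eps_1}\geq8D/c$, and put $h=g(K)$ and $M_k=K^kh$.

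We first treat $M=M_n$. Let $j_1,\ldots,j_n$ be independent and uniformly distributed on $\{0,\ldots,K-1\}$, and define $b_k=b_{k-1}-j_kM_{n-k}$. We construct nonempty $M_{n-k}$-separated sets $A_k$ of marked sites in row $b_k$, with $A_k$ depending only on $j_1,\ldots,j_k$. Start with $A_0=\{a_0\}$.

Suppose that $A_{k-1}$ is given, and write $M'=M_{n-k+1}$. Keeping every $4D$-th element, we obtain a $4DM'$-separated set $A'\subset A_{k-1}$ with $|A'|\geq|A_{k-1}|/(4D)$. For each $a\in A'$, choose a largest $M_{n-k}$-separated set $A(a)$ of marked sites of row $b_k$ in $[a-DM',\,a+2DM')$. These intervals are at distance at least $DM'$ from each other, so the union $A_k$ of the sets $A(a)$ is $M_{n-k}$-separated.

Apply Lemma~\ref{step} at the marked site $(a,b_{k-1})$, with $M_{n-k}$ in the role of $h$. It shows that $A(a)$ is nonempty, and that $|A(a)|<cK$ with probability at most $\eps_1$, conditionally on $j_1,\ldots,j_{k-1}$. Say that step $k$ \textbf{fails} if $|A(a)|<cK$ for more than half of the $a\in A'$. By Markov's inequality, this has conditional probability at most $2\eps_1$. By the choice of $K$,
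\[
|A_k|\geq
\begin{cases}
\dfrac{cK}{8D}\,|A_{k-1}|\geq K^{1-\eps_1}|A_{k-1}| & \text{if step $k$ does not fail,}\\[2ex]
\dfrac{1}{4D}\,|A_{k-1}|\geq K^{-\eps_1}|A_{k-1}| & \text{in any case.}
\end{cases}
\]

Let $F$ be the number of steps which fail. Conditioning successively gives
\[
\mathbb E(e^F)\leq\big(1+2\eps_1(e-1)\big)^n\leq e^{3.5\eps_1n},
\]
so $F\geq4\eps_1n$ with probability at most $e^{-\eps_1n/2}$. Outside this event, $|A_n|\geq K^{(1-5\eps_1)n}$. Since $M_1+\cdots+M_n\leq2M_n$, we always have $A_n\subset[a_0-2DM_n,\,a_0+4DM_n]$.

Now let $b\in(b_n-h,b_n]$. By Lemma~\ref{prop}, each $a\in A_n$ gives a marked site of row $b$ in $[a,a+Dh)$. As $A_n$ is $h$-separated, each site arises from at most $D$ elements of $A_n$. The $K^n$ possible intervals $(b_n-h,b_n]$ are equally likely and partition $(b_0-M_n,b_0]$. Therefore all but at most $e^{-\eps_1n/2}M_n$ of the rows in $(b_0-M_n,b_0]$ contain at least $K^{(1-5\eps_1)n}/D$ marked sites in $[a_0-2DM_n,\,a_0+5DM_n]$.

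For general $M\geq M_1$, choose $n$ with $M_n\leq M<KM_n$. The rows in $(b_0-M,b_0]$ are covered by at most $K$ blocks $(b_0-(i+1)M_n,\,b_0-iM_n]$ with $0\leq iM_n<M$. By Lemma~\ref{prop}, the last row of each block has a marked site in $[a_0,a_0+DM]$, and we apply the previous paragraph to that site. Since $n=\log M/\log K+O(1)$, for large $M$ we have
\[
K^{(1-5\eps_1)n}/D\geq M^{1-\eps}\qquad\text{and}\qquad Ke^{-\eps_1n/2}M_n\leq M^{1-\delta},
\]
where $\delta=\eps_1/(3\log K)$. None of the constants depends on $x$ or on $(a_0,b_0)$.
\end{proof}

\begin{remark}
Some arithmetic input is unavoidable. Replace $\R$ by $\mathbb F_2((1/t))$ and $p,q$ by $t,1+t$. The point $x=1$ then produces Pascal's triangle modulo $2$. Its first $N$ rows contain only about $N^{\log3/\log2}$ ones, and $(1+t)^n$ has $n^{1/2+o(1)}$ terms for almost all $n$. What fails is Lemma~\ref{perimeter}, because each dyadic scale contributes a fixed multiple of $W$ to the sum of the widths.
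\end{remark}

\section{Irrational orbits visit every interval $N^{2-o(1)}$ times}

\begin{theorem}\label{visits}
Let $x$ be irrational, let $I\subset\T$ be a nonempty open interval, and let $\eps>0$. Then
\[
\#\{0\leq a,b\leq N : p^aq^bx\in I\}\geq N^{2-\eps}
\]
for infinitely many $N$. If $x$ is not a Liouville number, this holds for all sufficiently large $N$.
\end{theorem}

\begin{proof}
Write $V(N)$ for the left-hand side, and take $k$ and $B$ from Lemma~\ref{furst}. Let $\mathcal N$ be the set of $n\geq0$ such that $(n,n)$ is marked for $kx$. If $n\notin\mathcal N$, then
\begin{equation}\label{diag}
\nm{(pq)^{n+1}kx}=pq\,\nm{(pq)^nkx}.
\end{equation}
These quantities are positive and at most $1/2$, so $\mathcal N$ is infinite.

Let $n\in\mathcal N$ be large, and put $M=\lfloor n/(2D)\rfloor$. Apply Proposition~\ref{main} with $\eps/2$ at the site $(n,n)$. It shows that $[0,4n]^2$ contains at least $\frac12M^{2-\eps/2}$ sites marked for $kx$. For each such site $(a,b)$, Lemma~\ref{furst} gives $(a',b')\in[a,a+B]\times[b,b+B]$ with $p^{a'}q^{b'}x\in I$. Hence
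\[
V(4n+B)\geq\frac{M^{2-\eps/2}}{2(B+1)^2}.
\]
Consequently, for any fixed $\Lambda\geq5$ and all large $n\in\mathcal N$, we have $V(N)\geq N^{2-\eps}$ whenever $5n\leq N\leq\Lambda n$. This proves the first statement.

If $x$ is not Liouville, there is an integer $A$ with $\nm{(pq)^nkx}\geq(pq)^{-An}$ for all large $n$. By \eqref{diag}, $\mathcal N$ then meets $[n,(A+1)n]$ for all large $n$. For $\Lambda=5(A+2)$, the intervals $[5n,\Lambda n]$ with $n\in\mathcal N$ therefore cover all large integers.
\end{proof}

\begin{remark}
The second statement needs a Diophantine hypothesis. Let $x=\sum_j(pq)^{-n_j}$, where $n_1=1$ and $n_{j+1}=2^{n_j}$, and take $N=n_{j+1}/2$ with $j$ large. Then $\nm{p^aq^bx}<1/3$ for $n_j\leq a,b\leq N$. So the orbit makes only $O(N\log N)$ visits to $(1/3,2/3)$.
\end{remark}

\section{Polynomially almost periodic invariant measures are atomic}

\begin{theorem}\label{measures}
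Let $\mu$ be an invariant measure. If for some $\delta>0$
\begin{equation}\label{pap}
\min_{1\leq d\leq N}\int\nm{p^dx-x}\,d\mu(x)=O(N^{-\delta}),
\end{equation}
then $\mu(\Q/\Z)=1$.
\end{theorem}

We deduce this from an inequality which holds for all invariant measures at once.

\begin{proposition}\label{ineq}
For every $\eps>0$ there is $M_1$ such that, for every invariant measure $\nu$ and every integer $M\geq M_1$,
\[
\nu\{y:\nm y\geq\eta\}\geq M^{-\eps}\,\nu\{y:\nm y\geq p^{-M}\}.
\]
\end{proposition}

\begin{proof}
Let $E$ be the set of $x\in\T$ with $\nm{p^{2DM}q^Mx}\geq p^{-M}$. By invariance, $\nu(E)=\nu\{\nm y\geq p^{-M}\}$. If $x\in E$, then by Lemma~\ref{prop}, row $M$ has a marked site in $[2DM,\,2DM+M]$. For large $M$, Proposition~\ref{main} with $\eps/2$ then gives at least $\frac12M^{2-\eps/2}$ marked sites in $[0,9DM]\times(0,M]$. Each site of this rectangle is marked with probability $\nu\{\nm y\geq\eta\}$. Taking expectations,
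\[
(9DM+1)\,M\,\nu\{\nm y\geq\eta\}\geq\tfrac12M^{2-\eps/2}\,\nu(E),
\]
and the claim follows for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{measures}]
For each $j$, choose $1\leq d_j\leq2^j$ with $\int\nm{(p^{d_j}-1)x}\,d\mu=O(2^{-\delta j})$. Let $\nu_j$ be the image of $\mu$ under multiplication by $p^{d_j}-1$. This measure is invariant, and Markov's inequality gives $\nu_j\{\nm y\geq\eta\}=O(2^{-\delta j})$. Proposition~\ref{ineq}, with $M=4^j$ and $\eps=\delta/4$, now yields
\[
\mu\big\{x:\nm{(p^{d_j}-1)x}\geq p^{-4^j}\big\}=O(2^{-\delta j/2}).
\]
By the Borel--Cantelli lemma, for $\mu$-almost every $x\in[0,1)$ and all large $j$ there is a rational $r_j$, with denominator less than $p^{2^j}$, such that $|x-r_j|<p^{-4^j}$. If $r_j\neq r_{j+1}$, then
\[
p^{-3\cdot2^j}<|r_j-r_{j+1}|<2p^{-4^j},
\]
which is false for $j\geq2$. So $(r_j)$ is eventually constant, and $x$ is rational.
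\end{proof}

\begin{corollary}\label{factors}
Let $(X,\sigma,m)$ be a probability-preserving system, and let $\varphi:X\to\T$ be measurable with $\varphi\circ\sigma=p\varphi$. Suppose that one of the following holds for some $\delta,\lambda>0$.
\begin{enumerate}
\item $X$ is a subshift with $\min_{1\leq d\leq N}m\{x: x_0\neq x_d\}=O(N^{-\delta})$, and there are maps $\varphi_r:X\to\T$, depending only on $x_{-r},\ldots,x_r$, with $\int\nm{\varphi-\varphi_r}\,dm=O(r^{-\lambda})$.
\item $\sigma$ is a rotation of a torus $\T^s$, $m$ is Haar measure, and $\int\nm{\varphi(z+t)-\varphi(z)}\,dm(z)=O(|t|^\lambda)$.
\end{enumerate}
If $\varphi_*m$ is $\times q$-invariant, then it is carried by the rationals.
\end{corollary}

\begin{proof}
For $\mu=\varphi_*m$, the integral in \eqref{pap} equals $\int\nm{\varphi\circ\sigma^d-\varphi}\,dm$. In case (1) this is at most
\[
2\int\nm{\varphi-\varphi_r}\,dm+(2r+1)\,m\{x_0\neq x_d\},
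\]
and we take $r=\lceil N^{\delta/2}\rceil$. In case (2), Dirichlet's theorem gives $1\leq d\leq N$ for which $\sigma^d$ is a rotation by a vector of size $O(N^{-1/s})$. In both cases \eqref{pap} holds with some positive exponent, and Theorem~\ref{measures} applies.
\end{proof}

\begin{remark}
Every Sturmian subshift satisfies the first condition in (1) with $\delta=1$, by Dirichlet's theorem. For the subshifts of \cite{CP23}, the estimates in Section~3 of that paper bound $m\{x_0\neq x_{d_k}\}$ by a quantity exponentially small in $k$. If the parameters $m_k$ of their substitutions are bounded, then $d_k$ grows at most exponentially, so the condition holds for these subshifts as well.
\end{remark}

Proposition~\ref{ineq} also applies to periodic orbits of every size.

\begin{corollary}
Let $I\subset\T$ be a nonempty open interval and let $\eps>0$. If $n$ is sufficiently large and coprime to $pq$, and $r$ is coprime to $n$, then at least a proportion $(\log n)^{-\eps}$ of the set $\{p^aq^br/n : a,b\geq0\}\subset\T$ lies in $I$.
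\end{corollary}

\begin{proof}
Let $\mu$ be the uniform measure on this set, and take $k$ and $B$ from Lemma~\ref{furst}. Let $\nu$ be the image of $\mu$ under multiplication by $k$. Both measures are invariant. If $n>k$, then $\nu$ is carried by $\{\nm y\geq1/n\}$. By Lemma~\ref{furst} and Proposition~\ref{ineq}, for large $n$,
\[
(B+1)^2\mu(I)\geq\nu\{\nm y\geq\eta\}\geq\lceil\log_pn\rceil^{-\eps/2}. \qedhere
\]
\end{proof}

\section{Almost all powers $q^n$ have $n^{1-o(1)}$ digit changes}

A \textbf{digit change} is a pair of adjacent unequal digits. Each involves a nonzero digit, so the number of nonzero digits is at least half the number of digit changes.

\begin{theorem}\label{digits}
For every $\eps>0$ there is $\delta>0$ such that, for all large $N$, the base $p$ expansion of $q^n$ has at least $N^{1-\eps}$ digit changes for all but at most $N^{1-\delta}$ of the integers $1\leq n\leq N$. Moreover, each word on $\{0,\ldots,p-1\}$ occurs at least $N^{2-\eps}$ times in total in the expansions of $q,q^2,\ldots,q^N$, once $N$ is large enough.
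\end{theorem}

\begin{proof}
We may assume that $\eps<1$. Let $x$ be a positive integer. There is $a\in\Z$ with $\eta\leq p^aq^Nx<p\eta$, so row $N$ has a marked site. Apply Proposition~\ref{main} there, with $M=N$ and with $\eps/2$. For large $N$ it gives:
\begin{equation}\label{rows}
\text{all but at most $N^{1-\delta}$ of the rows $1\leq n\leq N$ have at least $N^{1-\eps/2}$ sites marked for $x$.}
\end{equation}

Write $q^n=\sum_{i\in\Z}e_ip^i$, padding the expansion with zeros on both sides. The fractional part of $p^aq^n$ is $\sum_{j\geq1}e_{-a-j}p^{-j}$.

For the first statement take $x=p-1$, and fix $r\geq2$ with $(p-1)p^{-r}<\eta$. If the digits $e_{-a-1},\ldots,e_{-a-r}$ all equal $e$, then the fractional part of $p^aq^n$ is within $p^{-r}$ of $e/(p-1)$, and so $(a,n)$ is not marked. Each marked site of row $n$ therefore yields a digit change among these $r$ digits. A given change arises from fewer than $r$ sites, and the padding creates at most two changes. Every row counted in \eqref{rows} thus gives at least $N^{1-\eps/2}/r-2\geq N^{1-\eps}$ digit changes.

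For the second statement, let $I$ be the interior of the interval of points whose base $p$ expansion begins with the given word $w$. Take $k$ and $B$ from Lemma~\ref{furst}, and let $x=k$. If $(a,n)$ is marked and $n\geq1$, then $-\kappa n-O(1)\leq a<0$, and there are $0\leq a',b'\leq B$ such that the digits of $q^{n+b'}$ in places $-a-a'-1,\,-a-a'-2,\ldots$ begin with $w$. This occurrence of $w$ avoids the padding unless $a$ is within $O(1)$ of $0$ or of $-\kappa n$, where the constants depend only on $w$. Each occurrence arises from at most $(B+1)^2$ sites. Applying \eqref{rows} with $N-B$ in place of $N$, we find at least a constant times $N^{2-\eps/2}$ occurrences of $w$ in the expansions of $q,\ldots,q^N$. This exceeds $N^{2-\eps}$ for large $N$.
\end{proof}

\begin{remark}
Although $2$ and $10$ are not coprime, the decimal expansions of $2,4,\ldots,2^N$ together contain $N^{2-o(1)}$ nonzero digits. To see this, take $p=5$, $q=2$ and $x=1$ in \eqref{rows}. A marked site $(a,b)$ with $1\leq b\leq N$ has $a<0$, and $b-a\leq2N$ when $N$ is large. Since $5^a2^b=2^{b-a}/10^{-a}$ and $\eta=1/20$, the decimal digits of $2^{b-a}$ in places $-a-1$ and $-a-2$ are not both zero. Each nonzero digit arises in this way from at most two sites.
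\end{remark}

\begin{thebibliography}{BLMV09}

\bibitem[BCZ03]{BCZ} Y.~Bugeaud, P.~Corvaja and U.~Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. \textbf{243} (2003), 79--84.

\bibitem[BFN93]{BFN} R.~Blecksmith, M.~Filaseta and C.~Nicol, \emph{A result on the digits of $a^n$}, Acta Arith. \textbf{64} (1993), 331--339.

\bibitem[Bil08]{Bilu} Yu.~Bilu, \emph{The many faces of the subspace theorem}, S\'eminaire Bourbaki, Exp.~967, Ast\'erisque \textbf{317} (2008), 1--38.

\bibitem[BLMV09]{BLMV} J.~Bourgain, E.~Lindenstrauss, P.~Michel and A.~Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1705--1722.

\bibitem[Bug26]{Bug26} Y.~Bugeaud, \emph{On the binary representation of powers of $3$}, arXiv:2608.23017.

\bibitem[CP23]{CP23} D.~Creutz and R.~Pavlov, \emph{Low complexity subshifts have discrete spectrum}, Forum Math. Sigma \textbf{11} (2023), e96.

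\bibitem[CP24]{CP24} D.~Creutz and R.~Pavlov, \emph{On minimal subshifts of linear word complexity with slope less than $3/2$}, arXiv:2308.14901.

\bibitem[DW16]{DW16} T.~Dupuy and D.~E. Weirich, \emph{Bits of $3^n$ in binary, Wieferich primes and a conjecture of Erd\H{o}s}, J. Number Theory \textbf{158} (2016), 268--280.

\bibitem[Egg53]{Egg53} H.~G. Eggleston, \emph{On closest packing by equilateral triangles}, Proc. Cambridge Philos. Soc. \textbf{49} (1953), 26--30.

\bibitem[Erd79]{Erd79} P.~Erd\H{o}s, \emph{Some unconventional problems in number theory}, Math. Mag. \textbf{52} (1979), 67--70.

\bibitem[Fur67]{Fur67} H.~Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory \textbf{1} (1967), 1--49.

\bibitem[HS12]{HS12} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. (2) \textbf{175} (2012), 1001--1059.

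\bibitem[Joh92]{Joh92} A.~S.~A. Johnson, \emph{Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math. \textbf{77} (1992), 211--240.

\bibitem[Lag09]{Lag09} J.~C. Lagarias, \emph{Ternary expansions of powers of $2$}, J. Lond. Math. Soc. (2) \textbf{79} (2009), 562--588.

\bibitem[Led78]{Led78} F.~Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{287} (1978), A561--A563.

\bibitem[Rud90]{Rud90} D.~J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 395--406.

\bibitem[Sch77]{Sch77} H.~P. Schlickewei, \emph{The $\mathfrak p$-adic Thue--Siegel--Roth--Schmidt theorem}, Arch. Math. (Basel) \textbf{29} (1977), 267--270.

\bibitem[SS73]{SS73} H.~G. Senge and E.~G. Straus, \emph{PV-numbers and sets of multiplicity}, Period. Math. Hungar. \textbf{3} (1973), 93--100.

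\bibitem[Ste26]{Step26} R.~Stephan, \emph{Aperiodicity and subword complexity in the binary expansion of powers of three}, arXiv:2607.14774.

\bibitem[Ste80]{Ste80} C.~L. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. \textbf{319} (1980), 63--72.

\bibitem[Wes60]{Wes60} O.~Wesler, \emph{An infinite packing theorem for spheres}, Proc. Amer. Math. Soc. \textbf{11} (1960), 324--326.

\end{thebibliography}

\end{document}
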